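# Quasi-isometric rigidity of diagonal solvable Lie groups and horospherical products of any rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Grayevsky and Pallier proved that a completely solvable Lie group quasi-isometric to $\mathrm{Sol}_5$ is isomorphic to it. We prove the same for every group $\mathbb R^n\rtimes\mathbb R^k$ with $\mathbb R$-diagonalizable action, with no condition on dimension, rank, weights or unimodularity. We also treat many groups with Jordan blocks or non-abelian nilradical, and finitely generated groups quasi-isometric to them. The main step is a rigidity theorem for bilipschitz maps of asymptotic cones, proved by a Ramsey argument in place of coarse differentiation.

## 1. Introduction

Call a completely solvable Lie group $G$ *rigid* if every completely solvable group quasi-isometric to $G$ is isomorphic to $G$. Cornulier conjectures that all completely solvable groups are rigid [C2].

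### Previous results

- Grayevsky and Pallier [GP1] prove that $\mathrm{Sol}_5$ is rigid, and that finitely generated groups quasi-isometric to it are virtually lattices in it. Their proof runs through the list of five-dimensional groups. They leave open the classification of the family $G_{5,33}^{\alpha,\beta}=\mathbb R^3\rtimes\mathbb R^2$, with weights $(1,0),(0,1),(\alpha,\beta)$, which contains $\mathrm{Sol}_5$. Bourdon and Rémy [BR] distinguish its members on the line $\alpha+\beta=1$.
- Eskin, Fisher and Whyte [EFW] describe the quasi-isometries of $\mathrm{Sol}_3$ and its non-unimodular variants. Peng [Pe] does so for *unimodular* nondegenerate groups $\mathbb R^n\rtimes\mathbb R^k$. She obtains classification results within that class, and shows that finitely generated groups quasi-isometric to its members are virtually polycyclic.
- Ferragut [F] describes the quasi-isometries of non-unimodular Sol-like groups $(N_1\times N_2)\rtimes\mathbb R$. Deng and Ni [DN] show that these are not quasi-isometric to finitely generated groups. Both results concern *rank one*.
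- Direct products of negatively curved groups are studied in [KKL, GP2].

I also recall a 2026 announcement by OpenAI that virtual polycyclicity is a quasi-isometry invariant, based on a bounded-height theorem for unimodular groups. I have not been able to consult it, and nothing below depends on it. I therefore claim no novelty for height control in the unimodular case, or for polycyclicity as such.

### The groups

Let $A=\mathbb R^k$, and let $N=\prod_{i\in I}N_i$ be a finite product of nontrivial simply connected nilpotent Lie groups. Given a continuous homomorphism $\rho:A\to\prod_i\operatorname{Aut}(N_i)$, let $G=N\rtimes A$ have the law
$$(x,a)(y,a')=(x\cdot\rho(-a)y,\ a+a').$$
Put $h(x,a)=a$ and $\alpha_i(a)=\log\det\rho(a)|_{\mathfrak n_i}$. We always assume:

- the forms $\alpha_i$ are nonzero, and no two are positively proportional;
- all complex weights of $A$ on $\mathfrak n_i$ are positive multiples of $\alpha_i$;
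- $A_0=\bigcap_i\ker\alpha_i$ acts trivially.

Let
$$I_0=\{i\in I:\ \alpha_i\text{ is a linear combination of the other forms}\}.$$
Every linear relation among the forms involves only indices in $I_0$. Call $G$ *linked* if $I_0=I$. All unimodular $G$ are linked.

Call $G$ *diagonal* if $N$ is abelian and $\rho$ is diagonalizable. Every $\mathbb R^n\rtimes\mathbb R^k$ with $\mathbb R$-diagonalizable action is diagonal in this sense: group the weights by rays, and move the zero weight space into $A$.

Fix a left-invariant product Riemannian distance $d$ on $N$. The intrinsic distance on $h^{-1}(a)$ is $d_a(x,y)=d(\rho(a)x,\rho(a)y)$.

### Results

**Theorem A.** *The group $G$ is rigid in each of the following cases.*

1. *$G$ is diagonal.*
2. *$G$ is linked, and $N$ is either abelian, or two-step nilpotent with no weight occurring in both $[\mathfrak n,\mathfrak n]$ and $\mathfrak n/[\mathfrak n,\mathfrak n]$.*

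**Theorem B.** *Let $G$ be linked or diagonal. For every $K$ there is $D$ with the following property. Each $(K,K)$-quasi-isometry $F$ of $G$ has a permutation $\sigma$ of $I_0$, constants $c_i$ and bijections $\Phi_i:N_i\to N_{\sigma i}$ such that, whenever $F(x,a)=(x',a')$ and $i\in I_0$,*
$$|\alpha_{\sigma i}(a')-\alpha_i(a)-c_i|\le D,\qquad d_{a'}(x'_{\sigma i},\Phi_i(x_i))\le D .$$

**Theorem C.** *Let $G$ be linked and quasi-isometric to a finitely generated group $\Gamma$. Then $G$ is unimodular, and a finite-index subgroup of $\Gamma$ is a lattice in a simply connected solvable Lie group $S$. If $G$ is as in Theorem A, the real shadow of $S$ is $G$. If moreover $A_0=0$ and the weights on $\mathfrak n$ have multiplicity one, then $S\cong G$.*

Thus both parts of the Grayevsky–Pallier rigidity theorem hold for every $\mathrm{Sol}_{2n-1}$, $n\ge2$. Every $G_{5,33}^{\alpha,\beta}$ is rigid, which completes the classification of that family. Theorem A(2) also covers the regular horospheres in products of two or more rank-one symmetric spaces.

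The main advances are rigidity against *all* completely solvable groups, and the treatment of non-unimodular groups of arbitrary rank. Both rest on Theorem D below, which to my knowledge is new even for $\mathrm{Sol}_3$. We do not use the theorems of [EFW], [Pe] or [F]. Section 6 also removes the Cartan subalgebra hypothesis from the distortion theorem of [GP1].

## 2. Rigidity of fibred products of trees

A *branching tree* is an $\mathbb R$-tree $T$ with a height function $b:T\to\mathbb R$ satisfying two conditions.

- Each point starts a unique ray on which $b$ decreases at unit speed, and any two such rays merge.
- Through each point pass infinitely many vertical lines that are pairwise disjoint above it. A *vertical line* is an isometric section of $b$.

Let $x\wedge y$ be the point where the descending rays of $x$ and $y$ merge. Every path from $x$ to $y$ contains it, and $d(x,y)=b(x)+b(y)-2b(x\wedge y)$.

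Given branching trees $T_i$ and forms $\alpha_i$ as above, put
$$X=\{(a,(x_i))\in A\times\textstyle\prod_i T_i:\ b(x_i)=\alpha_i(a)\text{ for all }i\},$$
with the sum metric and the projection $h:X\to A$. A tuple $\omega=(\omega_i)$ of vertical lines defines a *flat* $\omega(a)=(a,(\omega_i(\alpha_i(a))))$. Every point lies on a flat.

**Theorem D.** *Let $f$ be an $L$-bilipschitz homeomorphism of $X$. There are a permutation $\sigma$ of $I_0$ and increasing $L'$-bilipschitz maps $\psi_i:\mathbb R\to\mathbb R$ such that*
$$\alpha_{\sigma i}\circ h\circ f=\psi_i\circ\alpha_i\circ h\qquad(i\in I_0).$$
*The constant $L'$ depends only on $L$ and the forms.*

The idea is to find many flats on which $h\circ f$ is almost the same function. Their images must then separate in the tree coordinates, and this constrains the function.

Call $i$ *split* if $\alpha_i$ is not in the span of the forms not proportional to it. Choose an inner product on $A\cong A^*$ making each split form orthogonal to all forms not proportional to it. Rescale the trees so that $|\alpha_i|=1$. These changes only affect the constants.

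### 2.1 Profiles

Let $\Delta_n=2^{-n}\mathbb Z\cap[-n,n]$. An *$n$-bush* with root $z$ at height $\tau$ is a finite nonempty set $B$ of vertical lines through $z$ with this property: for each $\omega\in B$ and each $t\in\Delta_n$ with $t>\tau$, there are $n$ lines of $B$ through $\omega(t)$ that are pairwise disjoint above it.

Every point is the root of an $n$-bush. The lines of an $n$-bush through a given point of it above the root again form an $n$-bush. We count a single line as a bush of every order, with $\tau=+\infty$.

**Lemma 1.** *Given $m$ and $r$, there is $n$ such that every $r$-colouring of a product $\prod_{i\in I}B_i$ of $n$-bushes is constant on some product of $m$-bushes $B_i'\subset B_i$.*

*Proof.* In each bush, select lines forming a complete $n$-ary tree whose branching levels are the $t\in\Delta_m$ above the root. If the leaves of one such tree are $r$-coloured and $n\ge rm$, the pigeonhole principle, applied level by level from the leaves, gives a monochromatic complete $m$-ary subtree.

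For a product, induct on the number of factors. Cut all trees but the last down to the arity required by the induction hypothesis. Colour each leaf of the last tree by the colouring it induces on the product of the others. Apply the one-tree case, and then the induction hypothesis. ∎

A *family* consists of heights $\tau_i$ and sequences of bushes $B_i^n\subset T_i$, rooted at height $\tau_i$, whose orders tend to infinity. We require the points $\omega(0)$, for $\omega\in\prod_iB_i^n$, to stay in a bounded set.

The maps $h\circ f\circ\omega:A\to A$ are uniformly Lipschitz, so they lie in a compact metrizable set for locally uniform convergence. By Lemma 1, after passing to a subsequence and to sub-bushes, *all* of them converge to a single map $w:A\to A$. We always thin families in this way, and call $w$ the *profile*. Put
$$w_j=\alpha_j\circ w,\qquad P=\{a:\alpha_i(a)>\tau_i\text{ for all }i\}.$$

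The distance between the ends of a path in a tree is at most twice the oscillation of $b$ along it. Hence $|a-a'|\le C\operatorname{diam}w([a,a'])$. In particular, **the derivative of $w$ is invertible wherever it exists.**

### 2.2 Twin systems

A *twin system* of $w$ for $(i,t)$ is a tuple of continuous functions $\delta_j:A\to[0,\infty)$, $j\in I$, satisfying:

- **(T1)** Each $\delta_j$ vanishes on $\{\alpha_i\le t\}$, and $\sum_j\delta_j\ge(\alpha_i-t)/L$.
- **(T2)** The function $w_j-\delta_j$ is locally constant on $\{\delta_j>0\}$.

Suppose $\delta_j(a)>0$, and let $s=w_j(a)-\delta_j(a)$. By (T2), the equality $\delta_j=w_j-s$ holds on an open and closed subset of $\{w_j>s\}$, hence on the component containing $a$. With (T1), this gives:

- **(T3)** On every path from $a$ to $\{\alpha_i\le t\}$, the function $w_j$ takes the value $w_j(a)-\delta_j(a)$.

*Twin systems exist whenever $t>\tau_i$.* Choose flats $\omega^n,\omega'^n$ of the family that differ only in the $i$th line, with these lines separating at heights $t_n\to t$. Let $y_j^n(a)$ and $y_j'^n(a)$ be the $T_j$-coordinates of $f\omega^n(a)$ and $f\omega'^n(a)$. Take $\delta_j$ to be a subsequential limit of $\frac12d(y_j^n,y_j'^n)$.

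Both sequences of flats have profile $w$, so (T1) follows from the bilipschitz inequality. Also $w_j-\delta_j=\lim b(y_j^n\wedge y_j'^n)$. If $\delta_j(a)>0$, both points eventually lie at least $\delta_j(a)/2$ above their meet. The meet is then constant on a neighbourhood of $a$ independent of $n$. This proves (T2).

**Lemma 2.** *Let $w$ be differentiable at $p$, with $\alpha_i(p)>\tau_i$. There is a unique $j$ with $dw_j(p)=c\alpha_i$ for some $c>0$, and $c\ge1/L$. If $\alpha_i(v)>0$, there is $\theta_0>0$ such that every twin system for $(i,\alpha_i(p))$ satisfies*
$$\delta_j(p+\theta v)=w_j(p+\theta v)-w_j(p)>0\qquad(0<\theta<\theta_0).$$

*Proof.* If $dw_j(p)$ is not a positive multiple of $\alpha_i$, choose $e$ with $\alpha_i(e)=-1$ and $dw_j(p)e\ge0$. Apply (T3) to the segment from $p+\theta v$ in direction $e$ to the hyperplane $\{\alpha_i=\alpha_i(p)\}$. It gives $\delta_j(p+\theta v)=o(\theta)$, uniformly in the twin system.

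By (T1), some $dw_j(p)$ is therefore a positive multiple of $\alpha_i$. It is unique because $dw(p)$ is invertible. For this $j$ we have $\delta_j(p+\theta v)\ge\theta\alpha_i(v)/L-o(\theta)$. Now use (T2) and $\delta_j(p)=0$. ∎

At a differentiability point $p\in P$ we thus get a permutation $\sigma_p:i\mapsto j$ of $I$. It is induced by an invertible linear map, so it preserves $I_0$, proportionality and splitness.

Call a segment $[a,a']$ *good* if $w$ is differentiable at almost all of its points. Suppose it is good and $\min_{[a,a']}w_j<s\le w_j(a)$. Then it contains a *record point below $s$*: a differentiability point $p\in(a,a')$ with
$$w_j(p)<s,\qquad dw_j(p)(a-p)>0,\qquad w_j>w_j(p)\text{ on }[a,p).$$
Indeed, the first hitting point of almost any level between the minimum and $s$ will do. This is because a Lipschitz function of one variable maps null sets, and its critical set, to null sets.

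Suppose that at such a point $dw_j(p)=c\alpha_i$, with $c>0$ and $\alpha_i(p)>\tau_i$. Lemma 2 and (T2) give, for every twin system for $(i,\alpha_i(p))$,
$$\alpha_i(a)>\alpha_i(p)>\alpha_i(a'),\qquad w_j(a)-\delta_j(a)=w_j(p).\tag{2.1}$$

### 2.3 Exchanging one coordinate

Take a family with profile $w$ and all $\tau_i$ finite, and fix $l\in I$. Replace each $B_l^n$ by an arbitrary line $\eta^n$ through its root, and thin. Call the resulting profile $u$ an *$l$-variant* of $w$.

Then $u=w$ on $\{\alpha_l\le\tau_l\}$. For $i\ne l$ and $t>\tau_i$, using the same lines in the coordinates other than $l$ produces twin systems of $u$ and $w$ for $(i,t)$ that **agree on this half-space**. Define the *face*
$$Y=\{\alpha_l=\tau_l,\ \ \alpha_i>\tau_i\text{ for }i\ne l\}.$$

**Lemma 3.** *For $q_0\in Y$, $q\in P$ and $j\in I_0$, we have $\min_{[q_0,q]}u_j=\min_{[q_0,q]}w_j$.*

*Proof.* By Fubini's theorem and continuity, we may assume that the segment is good for $u$ and $w$. We first show
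$$\min_{[q_0,q]}u_j\le\min_{[q_0,q]}w_j\qquad\text{for all }j\in I.\tag{2.2}$$
Otherwise take a record point $p$ of $w_j$ below $\min u_j$, and put $i=\sigma_p^{-1}j$. By (2.1), $i\ne l$. Take twin systems for $(i,\alpha_i(p))$ that agree at $q_0$. Then (2.1) for $w$ and (T3) for $u$ show that $u_j$ takes the value $w_j(p)$ on $[q_0,p]$. This is a contradiction.

The same argument with $u$ and $w$ exchanged proves the reverse inequality, once we establish the following claim.

*Claim. If $u$ is differentiable at $p\in P$ and $j_0\in I_0$, then $du_{j_0}(p)$ is a positive multiple of some $\alpha_i$.*

Suppose not. Lemma 2, applied to all $i\ne l$, then matches $I\setminus\{l\}$ bijectively with $I\setminus\{j_0\}$. So none of the nonzero forms $du_j(p)$ is a positive multiple of $\alpha_l$. For each $j\in I$, choose $e_j$ with $\alpha_l(e_j)=-1$ and $du_j(p)e_j>0$.

For small $r>0$, replace $\eta^n$ by an $n$-bush rooted at $\eta^n(\alpha_l(p)-r)$, and let $\tilde w$ be the resulting profile. Its Lipschitz constant is independent of $r$. The map $u$ is an $l$-variant of $\tilde w$, and the points $p+re_j$ lie in the new face. By (2.2),
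$$\tilde w_j(p+\theta e_j)\ge u_j(p)+\theta\,du_j(p)e_j-o(r)\qquad(0\le\theta\le r).\tag{2.3}$$

Let $j\ne j_0$ be matched with $i$. Take twin systems for $(i,\alpha_i(p))$ that agree at $p+re_j$. Lemma 2 for $u$ and (T3) for $\tilde w$ give $\theta\in[0,r]$ with $\tilde w_j(p+\theta e_j)=u_j(p)$. By (2.3), $\theta=o(r)$. Hence
$$\tilde w_j(p)=u_j(p)+o(r).$$
This also holds for $j_0$, because $\alpha_{j_0}$ is a combination of the other forms.

Finally, take a twin system of $\tilde w$ for $(l,\alpha_l(p)-r/2)$. The last estimate, (2.3) and (T3) give $\delta_j(p)=o(r)$ for every $j$. But (T1) gives $\sum_j\delta_j(p)\ge r/(2L)$. This contradiction proves the claim. ∎

### 2.4 Chains

Fix $\kappa>0$ with $(1+\kappa)\langle\alpha_i,\alpha_l\rangle<1$ for all $i\ne l$. Call a family *centred at $a$* if the numbers $\lambda_i=\alpha_i(a)-\tau_i$ are positive and $\max\lambda_i\le(1+\kappa)\min\lambda_i$.

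Take such a family, and points $p^n\in h^{-1}(a)$ whose coordinates $p_i^n$ lie above the roots of the $B_i^n$. Choose $l$ with $\lambda_l$ maximal. Replace $B_l^n$ by an $n$-bush rooted at the point below $p_l^n$ at height $\alpha_l(a)-\lambda_l/(1+\kappa)$. The new family is again centred at $a$.

Repeating this gives a *chain* of profiles $w^0=w,w^1,\dots$, with domains $P_0\supset P_1\supset\cdots$. It has three properties.

- Each $w^{m+1}$ is an $l$-variant of $w^m$, for the index $l$ chosen at that step.
- The point $q_0=a-\lambda_l\alpha_l$ lies in the corresponding face, by the choice of $\kappa$.
- If $hf(p^n)\to y$, then $w^m(a)\to y$, because all the $\lambda_i$ tend to zero.

From now on all $\tau_i$ are finite. The next lemma uses the surjectivity of $f$.

**Lemma 4.** *For $j\in I_0$, the function $w_j$ has no local minimum in $P$.*

*Proof.* Suppose $w_j\ge w_j(a_0)$ on a closed ball $B(a_0,2R)\subset P$. Take flats $\omega^n$ of the family, and $0<\varepsilon\ll R$. Move $f\omega^n(a_0)$ along a flat by the vector $-\varepsilon\alpha_j$, and let $p^n$ be the preimage of the new point. Then $d(p^n,\omega^n(a_0))=O(\varepsilon)$. After passing to a subsequence and moving $p^n$ by $o(1)$, we may assume that $h(p^n)=a$ is constant.

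The descending ray of $p_i^n$ joins $\omega_i^n$ above height $\alpha_i(a)-R$. Keep only the lines of $B_i^n$ through $\omega_i^n(\alpha_i(a)-R)$. This family is centred at $a$ and still has profile $w$. Form its chain towards $p^n$.

Let $\mu_m$ be the infimum of $w_j^m$ on $P_m\cap B(a,R)$. Lemma 3, applied to segments starting at $q_0\in B(a,R)$, gives $\mu_{m+1}\ge\mu_m$. Therefore
$$w_j(a_0)-\varepsilon=\lim_m w_j^m(a)\ge\mu_0\ge w_j(a_0),$$
which is absurd. ∎

**Lemma 5.** *For $j\in I_0$ and $a,a'\in P$, we have $w_j\ge\min(w_j(a),w_j(a'))$ on $[a,a']$.*

*Proof.* We first show that if $a,a'\in P$ are joined by a path in $\{w_j>s\}$, then $w_j\ge s$ on $[a,a']$. We may assume that the segment is good. If the assertion fails, take a record point $p$ below $s$. By (2.1) and (T3), $w_j$ takes the value $w_j(p)<s$ on the path, a contradiction.

Now suppose that $s=\min_{[a,a']}w_j$ is smaller than both endpoint values. Take balls $U,U'\subset P$ about $a,a'$ on which $w_j>s$. For every $s'<s$, the set $U\cup[a,a']\cup U'$ is path connected and lies in $\{w_j>s'\}$. So $w_j\ge s$ on all segments from $U$ to $U'$. These fill a neighbourhood of $[a,a']$. Thus $w_j$ has a local minimum, contrary to Lemma 4. ∎

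**Lemma 6.** *There is a permutation $\sigma$ of $I_0$ such that $w_{\sigma i}=\psi_i\circ\alpha_i$ on $P$ for all $i\in I_0$, where $\psi_i$ is Lipschitz and $\psi_i'\ge1/L$ almost everywhere. If $i$ is not split, $\psi_i$ is a polynomial.*

*Proof.* Let $E_\sigma$ be the closure in $P$ of the set of differentiability points with $\sigma_p|_{I_0}=\sigma$. These finitely many closed sets cover $P$. By Lemma 5 and continuity,
$$p\in E_\sigma,\quad a\in P,\quad\alpha_i(a)<\alpha_i(p)\quad\Longrightarrow\quad w_{\sigma i}(a)\le w_{\sigma i}(p).\tag{2.4}$$
On any convex open subset of $E_\sigma$, the function $w_{\sigma i}$ is therefore a nondecreasing function of $\alpha_i$. Its slope is at least $1/L$ by Lemma 2.

Some $E_\sigma$ has nonempty interior $\Omega$. Suppose $\Omega\ne P$. Then some open ball in $\Omega$ has a boundary point $q\in P\setminus\Omega$. Let $\nu$ be its outward normal at $q$. Since $q\notin\Omega$, we have $q\in E_{\sigma'}$ for some $\sigma'\ne\sigma$.

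Let $j=\sigma i=\sigma'i'$ with $i\ne i'$. We claim that $\langle\alpha_{i'},\nu\rangle<\langle\alpha_i,\nu\rangle$. Otherwise, for small $\varepsilon>0$, the vector $v=\alpha_i-\alpha_{i'}-\varepsilon\nu$ satisfies
$$\langle v,\nu\rangle<0,\qquad\alpha_i(v)>0,\qquad\alpha_{i'}(v)<0.$$
The first two inequalities give $w_j(q+\theta v)>w_j(q)$ for small $\theta>0$. The third then contradicts (2.4) for $\sigma'$.

Summing over $j\in I_0$ gives $\sum_{I_0}\langle\alpha_i,\nu\rangle<\sum_{I_0}\langle\alpha_i,\nu\rangle$, which is impossible. So $\Omega=P$.

If $i\in I_0$ is not split, neither is $\sigma i$. A linear relation for $\alpha_{\sigma i}$ then expresses $\psi_i\circ\alpha_i$ as a combination of functions $\psi_{i'}\circ\alpha_{i'}$, with $\alpha_{i'}$ not proportional to $\alpha_i$. For each such $i'$, differentiate this identity, as distributions, along a vector in $\ker\alpha_{i'}\setminus\ker\alpha_i$. We find that some derivative of $\psi_i$ vanishes. ∎

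**Lemma 7.** *In a chain centred at $a$, we have $w_j^{m+1}(a)=w_j^m(a)$ for all $j\in I_0$.*

*Proof.* Write $w=w^m$ and $u=w^{m+1}$. Let $\sigma$ be the permutation for $w$, and let $j=\sigma i$ with $i\in I_0\setminus\{l\}$.

Suppose $q'\in Y$, $q\in P_m$ and $\alpha_i(q)<\alpha_i(q')$. Then $w_j$ strictly decreases along $[q',q]$. Lemma 3, applied to all initial subsegments, gives $u_j(q)=w_j(q)$. We use this in three cases.

- If $\langle\alpha_i,\alpha_l\rangle<0$, take $q=a$ and $q'=q_0$.
- If $\langle\alpha_i,\alpha_l\rangle=0$, take $q=a$ and $q'=q_0+\varepsilon\alpha_i$.
- If $\langle\alpha_i,\alpha_l\rangle>0$, then $i$ and $j$ are not split, by our choice of inner product. So $u_j$ and $w_j$ are polynomials on $P_{m+1}$. Take $q'=q_0$, and $\theta$ with $\lambda_l\langle\alpha_i,\alpha_l\rangle<\theta<\lambda_l/(1+\kappa)$. The two polynomials agree near $a-\theta\alpha_i\in P_{m+1}$, hence at $a$.

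If $l\in I_0$, the remaining index $\sigma l$ follows by linear dependence. ∎

**Proof of Theorem D.** Fix $o\in X$ and a ball about $o$. Take a family rooted at the points at distance $R$ below the $o_i$. Let $w$ be its profile, with $\sigma,\psi_i$ as in Lemma 6.

If $R$ is large, then for every $p$ in the ball, the family is centred at $h(p)$ and its roots lie below the $p_i$. Apply Lemma 7 to the chain with $p^n=p$:
$$\alpha_{\sigma i}(hf(p))=w_{\sigma i}(h(p))=\psi_i(\alpha_i(h(p))).$$
This proves the assertion on every ball, with uniform constants. The data $\sigma,\psi_i$ are determined by $f$, so they are compatible as the ball grows. ∎

## 3. Proof of Theorem B

The passage from sublinear to bounded error follows the general pattern of [FM, EFW]. Write $\bar A=A/A_0$, and let a bar denote projection to $\bar A$.

Estimating the operator norms of $\rho(\pm v)$ gives constants $c,C>0$ such that, for $x\ne y$ in $N_i$ and $\alpha_i(v)\ge0$,
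$$c\alpha_i(v)-C\log(2+|\bar v|)\le\log\frac{d_{a+v}(x,y)}{d_a(x,y)}\le C\alpha_i(v)+C\log(2+|\bar v|).\tag{3.1}$$
In the diagonal case, the logarithmic error terms can be replaced by constants.

Up to multiplicative and additive constants,
$$d_G((x,a),(y,a'))\approx|a-a'|+\sum_i\log(1+d_a(x_i,y_i)).\tag{3.2}$$
For the upper bound, correct one coordinate at a time after moving in a direction that contracts it. For the lower bound, a path of length $\ell$ starting at height $a$ moves the $N$-coordinate by at most $\ell e^{C\ell}$ in the distance $d_a$.

**The asymptotic cone** (compare [C1]). Fix scales $r_n\to\infty$, a nonprincipal ultrafilter, and vectors $v_i$ with $\alpha_i(v_i)=1$. Consider sequences $x=(x_n)$ in $N_i$ with $\log(1+d(1,x_n))=O(r_n)$. By (3.1), the function
$$t\mapsto\lim r_n^{-1}\log d_{tr_nv_i}(x_n,y_n)$$
is either increasing and bilipschitz, or identically $-\infty$. Let $(x|y)$ be its zero in the first case, and $+\infty$ in the second. The triangle inequality gives $(x|z)\ge\min((x|y),(y|z))$.

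Identifying $(x,t)$ with $(y,t)$ for $t\le(x|y)$ therefore produces an $\mathbb R$-tree $T_i$ with height $t$. It is a branching tree: for distinct $z\in N_i$, the sequences $x_n\cdot\rho(-tr_nv_i)z$ give lines separating exactly at $(x,t)$. By (3.1) and (3.2), the cone of $G$ is bilipschitz to the resulting space $X$, compatibly with $h$, and with constants depending only on $G$.

Write $F(x,a)=((F_j(x,a))_j,\varphi(x,a))$ and $\varphi_j=\alpha_j\circ\varphi$. Constants below depend only on $G$ and $K$.

**Step 1: linear growth of heights.** For every $\varepsilon>0$ there is $r$, independent of $F$, with the following property. On each ball of radius $2r$, there are $\sigma$ and increasing $L'$-bilipschitz maps $\psi_i$ with
$$|\varphi_{\sigma i}-\psi_i\circ\alpha_i\circ h|\le\varepsilon r\qquad(i\in I_0).$$
Otherwise, translate counterexamples with $r\to\infty$ to the identity. Their rescaled ultralimit contradicts Theorem D.

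For $l\ne i$, choose $v_{il}$ with $\alpha_i(v_{il})=1$ and $\alpha_l(v_{il})<0$. Let $Q_i$ be the convex hull of these vectors. For small $\varepsilon$, testing along the $v_{il}$ shows that balls whose centres are within $r$ have the same $\sigma$. So $\sigma$ is constant. Summing along segments gives
$$\varphi_{\sigma i}(x,a+tv)-\varphi_{\sigma i}(x,a)\ge ct-C\qquad(v\in Q_i,\ t\ge0).\tag{3.3}$$
By (3.3), $\sigma$ is also the permutation of every cone map of $F$. It is therefore multiplicative in $F$, and unchanged by bounded perturbations.

**Step 2: boundary maps.** Put $j=\sigma i$, and take $v\in Q_i$. The points $F(x,a+tv)$ and $F(x,a+t'v)$ are at bounded distance when $|t-t'|\le1$. By (3.1) and (3.3), their $N_j$-coordinates are at $d_{\varphi(x,a)}$-distance at most $Ce^{-c't}$, for some $c'>0$. So $F_j(x,a+tv)$ converges as $t\to\infty$.

The same exponential estimate shows that the limit depends only on $x_i$:

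- to change $v$ to $v'$, join $a+tv$ to $a+tv'$ by $O(t)$ unit steps in $a+tQ_i$;
- to change $a$, note that the two rays stay at bounded distance;
- to change $x_l$ with $l\ne i$, use $v=v_{il}$, along which the two rays converge.

Call the limit $\Phi_i(x_i)$. Summing the geometric series gives
$$d_{\varphi(x,a)}(F_j(x,a),\Phi_i(x_i))\le C.\tag{3.4}$$

The maps $\Phi_i$ are unchanged by bounded perturbations of $F$. They also respect composition. Indeed, $F(x,a+tv)$ is boundedly close to a point with $j$th coordinate $\Phi_i(x_i)$; apply (3.4) to the second map at that point, and let $t\to\infty$. In particular, the $\Phi_i$ are bijections.

Applying (3.4) to $F$ and to a quasi-inverse gives:

**(3.5)** For every $R$ there is $R'$ such that, if one of the distances $d_a(x_i,y)$ and $d_{\varphi(x,a)}(\Phi_ix_i,\Phi_iy)$ is at most $R$, then the other is at most $R'$.

**Step 3: heights do not depend on $x$.** Let $x$ and $x'$ differ only in coordinate $l$, and put $v=\varphi(x',a)-\varphi(x,a)$. For $i\in I_0\setminus\{l\}$, choose $y\in N_i$ with $d_a(x_i,y)$ equal to a large constant.

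By (3.5), the distance from $\Phi_ix_i$ to $\Phi_iy$ lies in $[1,C]$ at both heights $\varphi(x,a)$ and $\varphi(x',a)$. So (3.1) gives
$$|\alpha_j(v)|\le C\log(2+|\bar v|)$$
for $j=\sigma i$. By linear dependence, this holds for all $j\in I_0$.

If $G$ is linked, these forms span $\bar A^*$, so $\bar v$ is bounded. If $G$ is diagonal, the logarithm is absent. In both cases, changing one coordinate at a time gives $\varphi_j(x,a)=\varphi_j(1,a)+O(1)$ for $j\in I_0$. Moreover, $d_{\varphi(x,a)}$ and $d_{\varphi(1,a)}$ are uniformly bilipschitz on $N_j$.

**Step 4: the slope is one.** By Step 3 and (3.5), the maps
$$\Phi_i:(N_i,d_a)\to(N_j,d_{\varphi(1,a)})$$
are coarse equivalences, uniformly in $a$. The spaces are geodesic, so these maps are uniform quasi-isometries.

Let $g_i$ be the degree of polynomial growth of $N_i$. Let $E\subset N_i$ be a $d_0$-ball whose radius $T$ is large in terms of $a$. The number of unit $d_a$-balls needed to cover $E$ is comparable to $e^{\alpha_i(a)}T^{g_i}$.

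The set $\Phi_iE$ lies between $d_{\varphi(1,0)}$-balls of radii $T/C$ and $CT$. So the number of unit $d_{\varphi(1,a)}$-balls needed to cover it is comparable to $e^{\varphi_j(1,a)-\varphi_j(1,0)}T^{g_j}$.

The two counts are uniformly comparable. Hence $g_i=g_j$ and $\varphi_j(1,a)=\varphi_j(1,0)+\alpha_i(a)+O(1)$. With Step 3 and (3.4), this proves Theorem B. ∎

## 4. Proof of Theorem A

We use the following known results. The first three are needed only when $I_0\ne I$.

- **[KKL, Theorem B].** Let $X_l$ be simply connected complete manifolds of pinched negative curvature. A quasi-isometry of $\mathbb R^m\times\prod X_l$ descends to quasi-isometries of the $X_l$, up to a permutation, with constants and errors controlled by its own constants.
- **[SX, Theorem 4.1 and Corollary 1.4].** Let $\mathbb R^n\rtimes\mathbb R$ be defined by a positive diagonal matrix that is not scalar. Its quasi-isometries fix the distinguished boundary point and induce quasi-similarities of controlled distortion on the complement. Hence they translate the height, up to an error controlled by their constants.
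- **[T, M].** A cobounded quasi-action on a real hyperbolic space of dimension at least two is quasi-isometrically conjugate to an isometric action.
- **[Pa].** The asymptotic cone of a simply connected nilpotent Lie group $M$ is its graded Carnot group $\operatorname{gr}M$. Lipschitz maps between Carnot groups are almost everywhere differentiable, and their differentials are graded homomorphisms.

Let $H$ be completely solvable, and let $q:H\to G$ be a quasi-isometry. Conjugating left translations by $q$ gives uniform quasi-isometries $F_s$ of $G$, for $s\in H$. The group $H$ is generated by one-parameter subgroups, so it has no nontrivial finite quotient. All the permutations attached to the $F_s$ are therefore trivial.

**Step 1: we may assume that $\bar h\circ q=\chi+O(1)$ for a continuous epimorphism $\chi:H\to\bar A$.**

If $G$ is linked, Theorem B gives, uniformly in $s$,
$$\bar h\circ F_s=\bar h+\beta(s)+O(1),\qquad\beta(s)=\bar hq(s)-\bar hq(1).\tag{4.1}$$

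Suppose $G$ is diagonal. The forms outside $I_0$ occur in no linear relation, so
$$G=G_0\times Z,\qquad Z=A_0\times\prod_{l\notin I_0}X_l,\qquad X_l=N_l\rtimes\mathbb R.$$
Here $G_0$ is built from the indices in $I_0$, and each $X_l$ is negatively curved.

By Theorem B, the $G_0$-component of $F_s(g,z)$ depends only on $g$, up to bounded error. The same holds for $F_{s^{-1}}$. So the maps $z\mapsto\operatorname{pr}_ZF_s(g,z)$ are uniform quasi-isometries of $Z$, and they descend to the $X_l$ by [KKL]. For different $g$, the resulting maps of $X_l$ are at finite distance. They thus have the same boundary map, and so are uniformly close. Hence $H$ quasi-acts coboundedly on each $X_l$.

If the action on $N_l$ is not scalar, this quasi-action translates the height up to bounded error, by [SX]. Otherwise $X_l$ is a real hyperbolic space, and we conjugate to an isometric action. A cobounded solvable group of isometries fixes a boundary point, which we move to the distinguished one. After composing $q$ with these conjugating maps, (4.1) holds again.

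By (4.1), $\beta$ is a locally bounded quasimorphism. Since $H$ is solvable, $\beta$ is at bounded distance from a homomorphism $\chi$. This homomorphism is locally bounded, hence continuous. Its image is cobounded, so it is onto.

**Step 2: linearization.** Put $M=\ker\chi$, which is connected, and $N'=N\times A_0$. Write $G=N'\rtimes\bar A$. Let $q_s(m)$ be the $N'$-coordinate of $q(ms)$, and let $c_s(m)=sms^{-1}$.

The map $q$ gives coarse equivalences from the cosets $Ms$ to the cosets $N'\chi(s)$, uniformly in $s$. Their intrinsic metrics are geodesic. Therefore the maps
$$\rho(\chi(s))\circ q_s\circ c_s:M\to N'$$
are uniform quasi-isometries. Also, each $q_s$ is at finite distance from $q_1$.

In particular, $M$ has polynomial growth. Being completely solvable, it is nilpotent.

Let $Q:\operatorname{gr}M\to\operatorname{gr}N'$ be a cone map of $q_1$. The maps $\operatorname{gr}\rho(\chi(s))\circ Q\circ\operatorname{gr}c_s$ are uniformly bilipschitz. Let $\Lambda:\operatorname{gr}\mathfrak m\to\operatorname{gr}\mathfrak n'$ be the Pansu differential of $Q$ at some point. It is an isomorphism, and
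$$\operatorname{gr}\rho(\chi(s))\circ\Lambda\circ\operatorname{gr}\operatorname{Ad}(s)$$
is bounded in $s$.

Along a one-parameter subgroup, the matrix entries of this expression are exponential polynomials with real exponents. Bounded functions of this kind are constant. So $\Lambda$ intertwines the adjoint action of $s$ with that of $\chi(s)\in G$.

**Step 3: recovering the group.** Let $\mathfrak c$ be a Cartan subalgebra of the Lie algebra $\mathfrak h$ of $H$. It surjects onto $\bar A$.

By hypothesis, $\mathfrak n'$ is at most two-step, and its derived algebra shares no weight with its abelianization. By Step 2, the same holds for $\mathfrak m$. The generalized weight decompositions therefore identify both algebras, $\mathfrak c$-equivariantly, with their graded algebras. So $\mathfrak m\cong\mathfrak n\oplus A_0$ as Lie algebras with a $\mathfrak c$-action.

The Fitting decomposition now gives $\mathfrak h=\mathfrak n\rtimes\mathfrak c$. Here $\mathfrak c$ is a central extension of $\bar A$ by $A_0$, and it acts on $\mathfrak n$ through $\bar A$ exactly as in $G$. It remains to show that $\mathfrak c$ is abelian.

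Restrict a quasi-inverse of $q$ to $\bar A\subset G$, and project to $H/N$. This is a coarsely Lipschitz section of $\chi$, up to bounded error. Pass to cones and take a Pansu differential. We obtain commuting vectors in the first layer of $\operatorname{gr}\mathfrak c$ whose images span $\bar A$. Since $\mathfrak c$ is at most two-step and its bracket factors through $\bar A$, the bracket vanishes. Hence $H\cong G$. ∎

## 5. Proof of Theorem C

Let $q:\Gamma\to G$ be a quasi-isometry with $q(1)=1$, and write $q(\gamma)=(x_\gamma,a_\gamma)$. Apply Theorem B to the induced quasi-action, and pass to a finite-index subgroup on which $\sigma$ is trivial.

We obtain an action $\gamma\mapsto\Phi_\gamma$ on $N$. We also obtain a quasimorphism $\beta:\Gamma\to\bar A$ with $\bar a_\gamma=\beta(\gamma)+O(1)$. Take $\beta$ homogeneous, so that $\beta(\gamma^{-1})=-\beta(\gamma)$.

**Unimodularity.** We use a counting argument; see [DN] for one in rank one.

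Let $U\subset N$ be the $d_0$-ball about $1$ of a large radius $R$. By (3.4) and (3.5), $\Phi_\gamma U$ lies between $d_{\beta(\gamma)}$-balls about $x_\gamma$ of radii $R_1$ and $R_2$. These radii are independent of $\gamma$, and $R_1$ is as large as we wish if $R$ is large. For $v\in\bar A$, put
$$S(v)=\{\gamma:\ |\beta(\gamma)-v|\le R,\ \ |\gamma|\le R|v|,\ \ \Phi_\gamma U\cap U\ne\emptyset\}.$$
Inversion is a bijection from $S(v)$ to $S(-v)$.

Let $v=tv_0$, where all $\alpha_i(v_0)\ne0$ and $t\to\infty$. The number of unit $d_v$-balls needed to cover $U$ is comparable to $\exp\sum_i\alpha_i(v)^+$.

If $\gamma\in S(v)$, then $x_\gamma$ is at bounded $d_v$-distance from $U$, and the $A_0$-component of $a_\gamma$ is $O(t)$. Conversely, each point $(x,v)$ with $x\in U$ is boundedly close to some $q(\gamma)$. For $R$ and $t$ large, this $\gamma$ belongs to $S(v)$. Therefore
$$\log|S(tv_0)|=t\sum_i\alpha_i(v_0)^++O(\log t).$$
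Comparing $v_0$ with $-v_0$ gives $\sum_i\alpha_i=0$. So $G$ is unimodular.

**Polycyclicity.** Being amenable and unimodular is a quasi-isometry invariant [Te]. So $\Gamma$ is amenable, and the homogeneous quasimorphism $\beta$ is a homomorphism.

The set $q(\ker\beta)$ lies within bounded distance of $N'=N\times A_0$. Each finitely generated subgroup of $\ker\beta$ thus has a Lipschitz map to $N'$ with uniformly finite preimages of unit balls. It has polynomial growth, and is virtually nilpotent by Gromov's theorem. Hence $\Gamma$ is elementary amenable.

The manifold $G$ is uniformly contractible and has bounded geometry. So $\Gamma$ has type $F_\infty$, and invariance of coarse cohomology [Ro] gives $H^*(\Gamma;\mathbb Z\Gamma)\cong H_c^*(G;\mathbb Z)$. This is $\mathbb Z$, concentrated in degree $\dim G$.

An elementary amenable group of type $FP_\infty$ has a finite-index solvable subgroup of type $F$ [KMN]. In our case that subgroup is a Poincaré duality group, and solvable Poincaré duality groups are polycyclic [B]. Finally, a polycyclic group is virtually a lattice in a simply connected solvable Lie group $S$ [Ra, Theorem 4.28].

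**The ambient group.** The real shadow of $S$ is a completely solvable group quasi-isometric to $S$. Its weights are the real parts of the complex weights of $S$ [C1]. Under the hypotheses of Theorem A, it is isomorphic to $G$.

Suppose also that $A_0=0$ and that the weights on $\mathfrak n$ have multiplicity one. The real parts of the weights of $S$ span a space of dimension $k$, so $\dim S/[S,S]\ge k$. Zero is thus a weight of $S$ of multiplicity at least $k$, while its multiplicity in $G$ is exactly $k$.

A pair of non-real conjugate weights of $S$ would give $G$ either further zero weights or a repeated nonzero weight. Both are impossible. So $S$ is completely solvable, and $S\cong G$. ∎

## 6. Distortion without the Cartan hypothesis

Let $S$ be completely solvable, with lower central series $C^j\mathfrak s$, and let $\xi\in C^j\mathfrak s\setminus C^{j+1}\mathfrak s$. Grayevsky and Pallier [GP1] prove that $\exp(\mathbb R\xi)$ has distortion $r^j$ if $\xi$ lies in a Cartan subalgebra. They ask whether this hypothesis is needed.

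**Proposition.** *The conclusion holds for every such $\xi$.*

*Proof.* For $j=1$, project to the abelianization. For $j\ge2$, let $\mathfrak r=\bigcap_nC^n\mathfrak s$, and let $\mathfrak c$ be a Cartan subalgebra. Since $\mathfrak s=\mathfrak c+\mathfrak r$, there is $\eta\in\mathfrak c$ with $\xi-\eta\in\mathfrak r$. Then $\eta\in C^j\mathfrak s\setminus C^{j+1}\mathfrak s$.

Both vectors lie in the nilpotent algebra $[\mathfrak s,\mathfrak s]$. By the Baker–Campbell–Hausdorff formula, $\exp(-t\eta)\exp(t\xi)$ is the exponential of an $\mathfrak r$-valued polynomial in $t$. By Osin's theorem [O], $\exp\zeta$ has length $O(\log(2+\|\zeta\|))$ in $S$ for $\zeta\in\mathfrak r$. So the lengths of $\exp(t\xi)$ and $\exp(t\eta)$ differ by $O(\log t)$. The latter is comparable to $t^{1/j}$ by [GP1]. ∎
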